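\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\sH}{\mathsf H}
\newcommand{\iso}{\mathrm{iso}}
\newcommand{\dv}{\nabla\cdot}
\renewcommand{\Re}{\operatorname{Re}}

\title[A generic elastic medium from one plane wave]{Determination of a generic elastic medium from one plane wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nonlinear inverse scattering problem for elastic waves with a single incident plane $P$-wave, observed for all times. For a generic smooth medium of any contrast, the response to this wave determines the response to every plane wave. We deduce that one wave determines the density and all $21$ elastic moduli of a generic medium near a homogeneous isotropic background. Combining the first result with a recent full data theorem, we also show that one wave determines a generic isotropic medium among all smooth isotropic media, with no smallness or geometric assumption.
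\end{abstract}

\maketitle

\section{Introduction}

The displacement $u$ of a linearly elastic solid satisfies
\begin{equation}\label{ewe}
\rho\,\partial_t^2u_i-\partial_j(c_{ijk\ell}\partial_ku_\ell)=0\quad\text{in }\R^3\times\R .
\end{equation}
The density $\rho$ is positive. The stiffness tensor $\mathbf C=(c_{ijk\ell})$ obeys $c_{ijk\ell}=c_{jik\ell}=c_{k\ell ij}$ and is positive definite on symmetric matrices. We call $m=(\mathbf C,\rho)$ a medium. It has $22$ independent components.

Fix a homogeneous isotropic background $m_0$ with Lam\'e constants $\lambda_0,\mu_0$ and density $1$. Its wave speeds are $c_p=\sqrt{\lambda_0+2\mu_0}>c_s=\sqrt{\mu_0}$. Let $\Omega$ be the open unit ball. We write $\M$ for the set of smooth media on $\R^3$ that equal $m_0$ in $\Omega^c$, and $\M_{\iso}$ for the isotropic ones. With the $C^\infty$ topology both are Baire spaces. A subset is \emph{residual} if it contains a countable intersection of open dense sets, and \emph{generic} refers to such a subset.

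Let $H_0$ be the Heaviside function and $\theta\in\mathbb S^2$. The background carries the plane waves $\alpha H_0(ct-\theta\cdot x)$, with $\alpha=\theta$, $c=c_p$ for $P$-waves and $\alpha\perp\theta$, $c=c_s$ for $S$-waves. Denote by $U(x,t;\theta,\alpha)$ the solution of \eqref{ewe} that equals this wave for $t\ll0$. The full data and the data of one $P$-wave are
\[
\A(m)=\big\{U(\cdot,\cdot;\theta,\alpha)|_{\Omega^c\times\R}\big\}_{\theta,\alpha},\qquad
\A_\theta(m)=U(\cdot,\cdot;\theta,\theta)|_{\Omega^c\times\R}.
\]

Lassas, Ma, Oksanen, Salo and Zhai \cite{LMOSZ} proved that nine plane waves determine an anisotropic perturbation in the problem linearized at $m_0$, and pointed out that the nonlinear problem is open. With full boundary data, anisotropic media have been recovered when they are piecewise constant \cite{CNO} or piecewise analytic with a symmetry \cite{dHNZ}. Generic ones have been recovered at the boundary \cite{ISSW}. For scalar equations, fixed angle results include generic uniqueness for potentials \cite{St} and uniqueness from two opposite directions \cite{RS}. Finitely many directions determine a metric close to the Minkowski metric up to a diffeomorphism \cite{ORS}.

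Our first theorem treats the nonlinear anisotropic problem with a single wave.

\begin{theorem}\label{thmA}
There is an open neighborhood $\mathcal U$ of $m_0$ in $\M$ with the following property. For each $\theta\in\mathbb S^2$ there is a residual set $\mathcal G\subset\mathcal U$ such that, if $m\in\mathcal G$, $\tilde m\in\mathcal U$ and $\A_\theta(m)=\A_\theta(\tilde m)$, then $m=\tilde m$.
\end{theorem}

Thus three measured functions determine $22$ unknown ones. Nothing generic is assumed about $\tilde m$.

The assumption on $m$ cannot be dropped. Given any five plane waves, choose a symmetric matrix $A\ne0$ orthogonal to their five strain directions. For $0\le h\in C_c^\infty(\Omega)$, adding $h\,A\otimes A$ to the background tensor changes none of these waves. There are even perturbations invisible to all $P$-waves. If $e_{ijk}$ is the permutation symbol, the tensor $f_{ijk\ell}=(e_{ikp}e_{j\ell q}+e_{i\ell p}e_{jkq})\partial_p\partial_qh$ has the elastic symmetries, and $\partial_j(f_{ijk\ell}\partial_k\partial_\ell\psi)=0$ for every $\psi$.

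\medskip

For isotropic media, \cite{LMOSZ} shows that one $P$-wave and one $S$-wave distinguish $m_0$ from its neighbors. See \cite{ISY} for rigidity with full data. Global uniqueness with full data was obtained recently in \cite{OAI,DD} for the static problem and in \cite{DDDZ} for the dynamic one. Using \cite{DDDZ}, we prove a global result with one wave.

\begin{theorem}\label{thmB}
For each $\theta\in\mathbb S^2$ there is a residual set $\mathcal G\subset\M_{\iso}$ such that, if $m\in\mathcal G$, $\tilde m\in\M_{\iso}$ and $\A_\theta(m)=\A_\theta(\tilde m)$, then $m=\tilde m$.
\end{theorem}

Both theorems rest on the next one, which is the main point of the paper. It allows arbitrary contrast, trapping and multiple characteristics. Its proof does not use unique continuation for the anisotropic system.

\begin{theorem}\label{thmC}
Let $\mathcal N$ be $\M$ or $\M_{\iso}$, and let $\theta\in\mathbb S^2$. There is a residual set $\mathcal G\subset\mathcal N$ such that, if $m\in\mathcal G$, $\tilde m\in\M$ and $\A_\theta(m)=\A_\theta(\tilde m)$, then $\A(m)=\A(\tilde m)$.
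\end{theorem}

For Theorem \ref{thmA} we also need uniqueness with full data, which we prove here.

\begin{theorem}\label{thmD}
The map $\A$ is injective on a neighborhood of $m_0$ in $\M$.
\end{theorem}

The closeness assumption in Theorem \ref{thmA} comes only from Theorem \ref{thmD}. We do not settle whether $\A$ is injective on all of $\M$. Unlike \cite{LMOSZ}, we use an infinite observation time and allow the support of $m-m_0$ to reach $\partial\Omega$. Our residual sets are not explicit, and we obtain no stability estimate.

The idea behind Theorem \ref{thmC} is that one wave excites every resonance of a generic medium. The scattering matrix of $\tilde m$ then inherits all the zeros of that of $m$, so their quotient is holomorphic. We show that generically this quotient cannot grow, and its behavior at zero frequency forces it to be the identity. The viewpoint is that of Lax and Phillips \cite{LP}. In one dimension the recovery of the scattering matrix from resonances is studied in \cite{Zw}, and the use of one source that excites all eigenfunctions appears for instance in \cite{AMR}. The splitting of multiple resonances follows the strategy of Klopp and Zworski \cite{KZ}. Theorem \ref{thmD} combines the velocity estimates of \cite{HSS} with a blow-up argument in the manner of \cite{Si}.

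Section \ref{secS} sets up the scattering matrix. Sections \ref{secZ} and \ref{secV} prove Theorem \ref{thmC}. The remaining theorems are proved in Section \ref{secL}.

\section{The scattering matrix}\label{secS}

In this section and the next, media need only be continuous. Pairings and transposes are complex bilinear. The letters $C,c$ in estimates denote positive constants. We put $\HH=\{\Re s>0\}$ and $X=H^1(\Omega;\C^3)$, and identify $X'$ with the $H^{-1}$ fields supported in $\overline\Omega$.

\subsection{Green operators}
Define $P_m(s)$ on $\R^3$ by
\[
\langle P_m(s)u,v\rangle=\int(c_{ijk\ell}\partial_ku_\ell\,\partial_jv_i+s^2\rho\,u\cdot v)\,dx .
\]
Korn's inequality gives
\begin{equation}\label{coer}
\Re\big(\bar s\langle P_m(s)u,\bar u\rangle\big)\ge c\Re s\,\big(\|\nabla u\|^2+|s|^2\|u\|^2\big),\qquad s\in\HH .
\end{equation}
Hence $G_m(s)=P_m(s)^{-1}:H^{-1}\to H^1$ is holomorphic in $\HH$, with norm at most $C|s|/\Re s$ for $|s|\ge1$. The index $0$ refers to $m_0$. Set
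\[
V_m=P_m-P_0,\qquad T_m=V_m-V_mG_mV_m .
\]
These are symmetric operators $X\to X'$, and $\|T_m(s)\|\le C|s|^5/\Re s$ for $|s|\ge1$.

A \emph{free solution} is a solution of $P_0(s)w=0$. The \emph{total field} of $w$ is
\[
u^m_w=w-G_mV_mw=w-G_0T_mw .
\]
It satisfies $V_mu^m_w=T_mw$. The resolvent identity gives $G_m=G_0-G_0T_mG_0$ and
\begin{equation}\label{aless}
\langle(T_m-T_{\tilde m})w,w'\rangle=\langle(V_m-V_{\tilde m})u^m_w,u^{\tilde m}_{w'}\rangle .
\end{equation}

With $r=|x-x'|$, the kernel of $G_0(s)$ is
\begin{equation}\label{kup}
\frac{e^{-sr/c_s}}{4\pi c_s^2r}\,I+\frac1{s^2}\nabla\nabla\frac{e^{-sr/c_p}-e^{-sr/c_s}}{4\pi r}.
\end{equation}
So $G_0(s):X'\to X$ is entire. The differences $G_0(s)-G_0(1)$ and $V_m(s)-V_m(1)$ are compact, and $I+V_mG_0$ is invertible at $s=1$. By the analytic Fredholm theorem, $T_m=(I+V_mG_0)^{-1}V_m$ is meromorphic in $\C$. It is holomorphic at $0$, since a static solution with $\nabla u\in L^2$ that tends to zero at infinity must vanish.

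\subsection{Definition and basic properties}
Let $\mathcal Y=L^2(\mathbb S^2;\C^3)$. On $\mathcal Y$ we use the operators
\[
(Jg)(\vartheta)=g(-\vartheta),\qquad (\Pi_pg)(\vartheta)=(\vartheta\cdot g(\vartheta))\vartheta,\qquad \Pi_s=I-\Pi_p .
\]
Define $E(s):\mathcal Y\to X$ by
\[
E(s)g(x)=\sum_{\iota\in\{p,s\}}c_\iota^{-3/2}\int_{\mathbb S^2}e^{-s\vartheta\cdot x/c_\iota}\,\Pi_\iota g(\vartheta)\,d\vartheta .
\]
Then $E(-s)=E(s)J$. With $\kappa=1/(8\pi^2)$, formula \eqref{kup} gives $G_0(s)-G_0(-s)=-\kappa sE(s)E(-s)^T$. Since $V_m$ is even in $s$, it follows that
\begin{equation}\label{optical}
T_m(s)-T_m(-s)=\kappa s\,T_m(s)E(s)E(-s)^TT_m(-s).
\end{equation}
The scattering matrix and its symmetric form are
\[
S_m(s)=I+\kappa sE(-s)^TT_m(s)E(s),\qquad \Sigma_m=JS_m=J+\kappa sE^TT_mE .
\]

\begin{lemma}\label{lemS}
The operator $S_m-I$ is of trace class and holomorphic near $\overline\HH$. Moreover $S_m$ is unitary on $i\R$, and $S_m(s)=I+O(s^2)$ as $s\to0$. For $s\in\HH$ with $|s|\ge1$, the singular values $\sigma_j$ of $S_m(s)-I$ satisfy
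\begin{equation}\label{sing}
\sum_j\log(1+\sigma_j)\le C\ell(s)^3,\qquad \ell(s)=|s|+\log^+\frac1{\Re s}.
\end{equation}
In trace norm, $S_m$ depends continuously on $m\in C^0$, locally uniformly in $\HH$.
\end{lemma}

\begin{proof}
Truncating the exponential series at degree $L$ approximates $E(s)$ within $Ce^{C|s|-L}$ by an operator of rank $O(L^2)$. So the singular values of $E(s)$ are at most $Ce^{C|s|-c\sqrt j}$. This gives the trace class property, the continuity, and $\sigma_j\le e^{C\ell(s)-c\sqrt j}$, which implies \eqref{sing}.

On $i\R$ we have $S_m(s)^*=I-\kappa sE(-s)^TT_m(-s)E(s)$. By \eqref{optical} this is the inverse of $S_m(s)$ away from the poles of $T_m$. Being bounded on $i\R$, the meromorphic function $S_m$ has no pole there. Finally, $E(0)g$ is a constant vector and is annihilated by $V_m(0)$, so $S_m'(0)=0$.
\end{proof}

\subsection{Spherical waves}
Let $(Y_j)$ be the real orthonormal basis of $\mathcal Y$ formed by the normalized fields
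\[
Y\vartheta,\qquad \nabla_{\mathbb S^2}Y,\qquad \vartheta\times\nabla_{\mathbb S^2}Y ,
\]
where $Y$ runs through real spherical harmonics of degree $l$, with $l\ge1$ in the last two cases. We call these types 1, 2 and 3. Each $Y_j$ is an eigenvector of $J$.

Put $k=s/c_p$ for type 1 and $k=s/c_s$ otherwise. The modified spherical Bessel function $i_l$ has no zeros in $\HH$. The Funk--Hecke formula gives
\begin{equation}\label{sph}
E(s)Y_j=\gamma_jv_j,\qquad\gamma_j=i_l(k).
\end{equation}
Here $v_j$ is, up to a nonzero constant depending only on the type and a sign,
\[
\frac{\nabla\varphi}k,\qquad\frac{\nabla\times(x\times\nabla\varphi)}{k\sqrt{l(l+1)}},\qquad\frac{x\times\nabla\varphi}{\sqrt{l(l+1)}},\qquad\text{where }\ \varphi=\frac{i_l(k|x|)}{i_l(k)}\,Y\Big(\frac x{|x|}\Big).
\]
In particular, for $s\in\HH$ the operator $E(s)$ is injective, and $\dv E(s)g=0$ only if $\Pi_pg=0$. A free solution near $\overline\Omega$ has an expansion in the $v_j$ that converges in $X$. To see this, split it into its pressure and shear parts and use the standard Helmholtz and Maxwell expansions \cite{CK}.

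The function $\varphi$ solves $(k^2-\Delta)\varphi=0$ in $\Omega$ with boundary value $Y$. Elliptic estimates therefore give
\begin{equation}\label{poly}
\|\varphi\|_{H^3(\Omega)}+\|v_j\|_X\le C(|s|+l)^C\qquad(|\arg s|\le2\pi/5,\ |s|\ge1).
\end{equation}

\subsection{The data}
Fix $\theta$ and define
\[
w_\theta(s)=\theta e^{s\theta\cdot x/c_p},\qquad r_m(s)=E(s)^TT_m(s)w_\theta(s).
\]
The function $r_m$ is holomorphic in $\HH$.

\begin{lemma}\label{lemdata}
Let $m,\tilde m\in\M$.

\textup{(a)} We have $\A(m)=\A(\tilde m)$ if and only if $S_m=S_{\tilde m}$. In that case $G_mf=G_{\tilde m}f$ outside $\overline\Omega$, for $s\in\HH$ and every $f\in H^{-1}$ supported outside $\overline\Omega$.

\textup{(b)} If $\A_\theta(m)=\A_\theta(\tilde m)$, then $\Sigma_m^{-1}r_m=\Sigma_{\tilde m}^{-1}r_{\tilde m}$ as meromorphic functions in $\HH$.
\end{lemma}

\begin{proof}
The Laplace transform of the scattered wave is $-s^{-1}G_0T_mw$, where $w=\alpha e^{-s\theta\cdot x/c}$. If the data of this wave agree, then $G_0(T_m-T_{\tilde m})w$ has compact support. Hence $(T_m-T_{\tilde m})w$ annihilates every free solution in $\R^3$. If this holds for all $\theta$ and $\alpha$, integration over $\theta$ gives $S_m=S_{\tilde m}$.

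Conversely, if $S_m=S_{\tilde m}$, the spherical wave expansion gives $\langle(T_m-T_{\tilde m})w,w'\rangle=0$ for all free solutions $w,w'$ near $\overline\Omega$. Taking these to be plane waves or fields $G_0f$ proves (a).

Under the hypothesis of (b), we have $E(z)^T(T_m-T_{\tilde m})(z)w_\theta(-z)=0$ in $\HH$, and so in $\C$. By \eqref{optical},
\[
\Sigma_m(s)\,E(-s)^TT_m(-s)w_\theta(s)=r_m(s),
\]
and the same holds for $\tilde m$. Now take $z=-s$.
\end{proof}

\section{Determination of the scattering matrix by its zeros}\label{secZ}

This section is devoted to the following result.

\begin{proposition}\label{propZ}
For $m$ in a residual subset of $\mathcal N$, the following holds. If $\tilde m\in\M$ and $S_m^{-1}S_{\tilde m}$ is holomorphic in $\HH$, then $S_m=S_{\tilde m}$.
\end{proposition}

\subsection{Growth of the quotient}
Let $m,\tilde m$ be continuous media such that $B=S_m^{-1}S_{\tilde m}=\Sigma_m^{-1}\Sigma_{\tilde m}$ is holomorphic in $\HH$. Put
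\[
\beta_j=Y_j^TBY_j,\qquad\psi_j=\log^+|\beta_j| .
\]
By Lemma \ref{lemS}, $\psi_j$ is subharmonic in $\HH$, continuous on $\overline\HH$, and zero on $i\R$.

\begin{lemma}\label{lemPL}
We have $\psi_j(s)\le C\langle s\rangle^3$ in $\HH$. If in addition $\psi_j(s)\le C_j\langle s\rangle^{1/2}$ for $|\arg s|\le\pi/4$ and every $j$, then $B=I$.
\end{lemma}

\begin{proof}
Let $d=\det S_m$. We use the standard bounds $|d|\le\prod(1+\sigma_j)$ and $\|S_m^{-1}\|\le|d|^{-1}\prod(1+\sigma_j)$; see \cite{GK}. With \eqref{sing} they give
\[
\log^+|d|\le C\ell^3,\qquad\psi_j\le C\ell^3+\log^-|d| .
\]
Since $|d|=1$ on $i\R$, Carleman's formula \cite[Chapter V]{Le} shows that
\[
\int_{-\pi/2}^{\pi/2}\log|d(Re^{i\phi})|\cos\phi\,d\phi\ge-CR
\]
for large $R$. Therefore $\int\psi_j(Re^{i\phi})\cos\phi\,d\phi\le CR^3$. At points with $|s|\le R/2$, the harmonic measure of the half disc of radius $R$ has density at most $C\cos\phi$ on the arc. The cubic bound follows.

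Now assume the additional bound. The sectors $\pi/4\le\pm\arg s\le\pi/2$ have opening less than $\pi/3$. Apply the Phragm\'en--Lindel\"of principle there to $\psi_j-C'\Re\sqrt{s+1}$, with $C'$ large. This gives $\psi_j=O(\langle s\rangle^{1/2})$ in all of $\HH$. A second application, in $\HH$, gives $|\beta_j|\le1$.

The harmonic function $1-\Re\beta_j$ is thus nonnegative in $\HH$, and it is $O(|s|^2)$ at the boundary point $0$. By Hopf's lemma it vanishes, so $\beta_j=1$. On $i\R$ the operator $B$ is unitary with all diagonal entries equal to $1$. Hence $B=I$.
\end{proof}

\subsection{A radial perturbation}
We shall obtain the additional bound by adding a small radial perturbation that reaches $\partial\Omega$. Fix an integer $q\ge1$ and let $a(x)=(1-|x|^2)_+^q$. For $\epsilon=(\epsilon_1,\epsilon_2)$, let $m_\epsilon$ be the isotropic medium with
\[
\lambda=\lambda_0+\epsilon_1a,\qquad\mu=\mu_0,\qquad\rho=1+\epsilon_2a .
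\]
Write $\Gamma_R=\{|\arg s|\le\pi/3,\ R\le|s|\le2R\}$. We use Cartan's estimate in the following form \cite[Chapter I]{Le}.

\begin{proposition}\label{cartan}
Let $K$ be a compact subset of a domain $D\subset\C$, and let $A,t\ge1$. Suppose that $F$ is holomorphic in $D$, $|F|\le e^A$, and $\max_K|F|\ge e^{-A}$. Then $|F|\ge e^{-CAt}$ on $K$ outside discs whose radii sum to at most $Ce^{-t}$. The constant $C$ depends only on $K$ and $D$.
\end{proposition}

\begin{lemma}\label{lemshell}
There is $\epsilon_0>0$ such that for almost every $\epsilon\in[0,\epsilon_0]^2$ and all sufficiently large $R\in2^{\mathbb N}$, the following holds for $s\in\Gamma_R$ outside a set of area $R^{-4}$. The operator $\Sigma_{m_\epsilon}(s)$ is invertible, and the numbers
\[
\Xi_{ij}=\kappa s\,\gamma_i\gamma_j\,Y_i^T\Sigma_{m_\epsilon}^{-1}Y_j
\]
satisfy $\sum_{i,j}|\Xi_{ij}|\,\|v_i\|_X\|v_j\|_X\le e^{\sqrt R}$.
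\end{lemma}

\begin{proof}
The operator $\Sigma_{m_\epsilon}$ commutes with the action of $O(3)$. By Schur's lemma it is block diagonal in the basis $(Y_j)$, with blocks that depend only on $l$. For $l\ge1$, types 1 and 2 form a $2\times2$ block. Type 3 has the opposite parity and forms a scalar block. For $l=0$ there is one scalar block. By \eqref{sph}, on each block
\[
\Xi=(\operatorname{diag}(d_j)+M)^{-1},\qquad d_j=\pm(\kappa s\gamma_j^2)^{-1},\qquad M_{ij}=\langle T_{m_\epsilon}v_i,v_j\rangle .
\]
Choose $\epsilon_0$ so that the coercivity \eqref{coer} persists for $s\in\Gamma_R$ and complex $|\epsilon_i|<2\epsilon_0$. Then $M$ is holomorphic in $\epsilon$, and $|M_{ij}|\le C(R+l)^C$.

The inequality $|i_l(k)|\le|k|^le^{|k|}/l!$ shows that $|\gamma_j|\le e^{-l}$ for $l>KR$, if $K$ is a large constant. These blocks satisfy $\|\Xi\|\le Ce^{-l}$ and make a bounded contribution to the sum. It remains to treat $l\le KR$.

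Label the waves of a given degree by their type, and put
\[
a_1(s)=\int a\,(\dv v_1)^2dx,\qquad a_i(s)=s^2\int a\,v_i\cdot v_i\,dx\quad(i=2,3).
\]
These functions are holomorphic and bounded by $R^C$ on a fixed neighborhood of $\Gamma_1$ dilated by $R$.

At $s=R$ they are at least $R^{-C}$. Indeed, the fields are then real, and the radial factor $f$ of $\varphi$ satisfies $f(1)=1$ and $|f'|\le R^C$ on $[1/2,1]$ by \eqref{poly}. The integrals over $|x|=r$ of $(\dv v_1)^2$, $(x\cdot v_2)^2$ and $|v_3|^2$ are all at least $R^{-C}f(r)^2$ for such $r$.

Proposition \ref{cartan} with $t=\log^2R$ now gives
\begin{equation}\label{ai}
|a_i(s)|\ge\eta:=e^{-C\log^3R}
\end{equation}
on $\Gamma_R$ outside a set of area $O(R^{-\infty})$.

Fix $s$ satisfying \eqref{ai}. For the $2\times2$ block let
\[
\Phi(\epsilon)=\frac{(d_1+M_{11})(d_2+M_{22})-M_{12}^2}{(1+|d_1|)(1+|d_2|)} .
\]
Then $|\Phi|\le R^C$ and $\|\Xi\|\le R^C/|\Phi|$. We claim that
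\begin{equation}\label{Philow}
\max_{|\epsilon_1|,|\epsilon_2|\le\epsilon_0}|\Phi(\epsilon)|\ge c\eta^4 .
\end{equation}

When $\epsilon_2=0$, the perturbation annihilates the divergence-free field $v_2$. Thus $M_{12}=M_{22}=0$ there, and $\partial_{\epsilon_2}M_{22}=a_2$ by \eqref{aless}. The function $F(\epsilon_1)=d_1+M_{11}(\epsilon_1,0)$ has $F(0)=d_1$ and $F'(0)=a_1$. By Cauchy's inequality there is $\epsilon_1$ with $|\epsilon_1|\le\epsilon_0$ and $|F(\epsilon_1)|\ge c\eta(1+|d_1|)$.

At $(\epsilon_1,0)$, the numerator of $\Phi$ equals $Fd_2$, and its $\epsilon_2$-derivative equals $Fa_2+d_2\partial_{\epsilon_2}M_{11}$. If $|d_2|\ge\eta^3$, the first expression proves \eqref{Philow}. Otherwise the second has modulus at least $c\eta^2(1+|d_1|)$, because $\eta R^C\to0$. Cauchy's inequality then proves \eqref{Philow}.

For a scalar block take $\Phi=(d+M)/(1+|d|)$. Here \eqref{Philow} follows in the same way as the bound for $F$, using $a_3$, or $a_1$ when $l=0$.

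Apply Proposition \ref{cartan} first in $\epsilon_1$ and then in $\epsilon_2$, each time with $t=\log^2R$. We obtain $|\Phi|\ge e^{-C\log^7R}$ on $[0,\epsilon_0]^2$ outside a set of measure $O(R^{-\infty})$. Only $O(R)$ degrees are involved. So all blocks are invertible, and the asserted estimate holds, for $(s,\epsilon)\in\Gamma_R\times[0,\epsilon_0]^2$ outside a set of measure $O(R^{-\infty})$. Then $\Sigma_{m_\epsilon}$ is injective, hence invertible by the Fredholm alternative. Fubini's theorem and the Borel--Cantelli lemma finish the proof.
\end{proof}

\begin{lemma}\label{lemdense}
Let $\epsilon$ be as in Lemma \ref{lemshell}. Let $m$ be a continuous medium that equals $m_\epsilon$ for $|x|\ge r_0$, where $r_0<1$. If $\tilde m$ is a continuous medium and $S_m^{-1}S_{\tilde m}$ is holomorphic in $\HH$, then $S_m=S_{\tilde m}$.
\end{lemma}

\begin{proof}
Let $s\in\Gamma_R$. If $u\in X$ solves $P_{m_\epsilon}(s)u=0$ in $\Omega$, then
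\begin{equation}\label{agmon}
\|u\|_{H^1(|x|<r_0)}\le Ce^{-cR}\|u\|_X .
\end{equation}
To see this, take $r_0<r_1<1$ and $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\{|x|\le r_1\}$. For small $\delta>0$, conjugation by $e^{\delta R(r_1-|x|)_+}$ preserves \eqref{coer}. This weight equals $1$ on the support of $P_{m_\epsilon}(s)(\chi u)$, and \eqref{agmon} follows.

Let $X_s\subset X$ be the space of free solutions in $\Omega$, and regard $W=T_m-T_{m_\epsilon}$ as a map $X_s\to X_s'$. By \eqref{aless} and \eqref{agmon}, $\|W\|\le Ce^{-cR}$. Outside the exceptional set of Lemma \ref{lemshell}, the operator
\[
Z=\kappa sE\Sigma_{m_\epsilon}^{-1}E^T=\sum_{i,j}\Xi_{ij}\,v_i\otimes v_j:X_s'\to X_s
\]
has norm at most $e^{\sqrt R}$. Hence $\|WZ\|\le1/2$ for large $R$.

Since $\Sigma_m=\Sigma_{m_\epsilon}+\kappa sE^TWE$, we have $\Sigma_m\Sigma_{m_\epsilon}^{-1}E^T=E^T(I+WZ)$. Off the discrete zero set of $\det S_m$ this yields
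\[
B-I=\kappa s\,\Sigma_{m_\epsilon}^{-1}E^T(I+WZ)^{-1}(T_{\tilde m}-T_m)E .
\]
Taking a diagonal entry, we get
\[
\beta_j-1=\sum_i\Xi_{ji}\big\langle(I+WZ)^{-1}(T_{\tilde m}-T_m)v_j,\,v_i\big\rangle .
\]
So $\psi_j\le C\sqrt R$ on $\Gamma_R$ outside a set of area $R^{-4}$. On that set $\psi_j\le CR^3$ by Lemma \ref{lemPL}. The sub-mean value inequality on unit discs gives $\psi_j\le C\langle s\rangle^{1/2}$ for $|\arg s|\le\pi/4$. Lemma \ref{lemPL} now gives $B=I$.
\end{proof}

\subsection{The category argument}
\begin{proof}[Proof of Proposition \ref{propZ}]
Let $\mathcal K_N$ consist of the media equal to $m_0$ in $\Omega^c$ with Lipschitz constant at most $N$ and with $\mathbf C,\rho\ge1/N$. This set is compact in $C^0$. Let $\mathcal F_N$ be the set of continuous media $m$ for which some $\tilde m\in\mathcal K_N$ satisfies
\[
S_m^{-1}S_{\tilde m}\text{ is holomorphic in }\HH,\qquad\max_{1\le s\le2}\|S_m(s)-S_{\tilde m}(s)\|\ge1/N .
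\]
Every $m\in\mathcal N$ that violates the proposition lies in some $\mathcal F_N$.

The set $\mathcal F_N$ is closed in $C^0$. Indeed, the competitors have a convergent subsequence. The quotients then converge uniformly on circles that avoid the zeros of the limiting determinant. By the maximum principle the limit is holomorphic.

Suppose that $\mathcal F_N\cap\mathcal N$ has an interior point. Media that equal $m_0$ near $\partial\Omega$ are dense in $\mathcal N$. So $\mathcal F_N$ contains all elements of $\mathcal N$ in a $C^k$ ball around such a medium $m'$, for some $k$. Take $q=k+1$ and a small $\epsilon$ as in Lemma \ref{lemshell}. Then $m=m'+m_\epsilon-m_0$ is a $C^k$ limit of elements of $\mathcal N$ in this ball. Thus $m\in\mathcal F_N$, contrary to Lemma \ref{lemdense}. Hence each $\mathcal F_N\cap\mathcal N$ is nowhere dense.
\end{proof}

\section{Analysis of the zeros seen by one $P$-wave}\label{secV}

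We now show that one wave detects all zeros of a generic scattering matrix, and deduce Theorem \ref{thmC}. A zero $s_0\in\HH$ of $\det S_m$ is called \emph{visible} if $g^Tr_m(s_0)\ne0$ for some $g\in\ker\Sigma_m(s_0)$.

\begin{proposition}\label{propV}
For $m$ in a residual subset of $\mathcal N$, all zeros of $\det S_m$ in $\HH$ are simple and visible.
\end{proposition}

\begin{proof}
For a compact set $K\subset\HH$, the media whose zeros in $K$ are simple and visible form an open set. It suffices to show that this set meets every nonempty open $\mathcal O\subset\mathcal N$. After shrinking $\mathcal O$, we can choose an open set $D$ with $K\subset D\Subset\HH$ such that no medium in $\mathcal O$ has a zero on $\partial D$ and the total multiplicity in $D$ is constant.

Among the media in $\mathcal O$ that equal $m_0$ near $\partial\Omega$, choose $m$ by the following successive requirements:
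\begin{enumerate}
\item the number of distinct zeros in $D$ is maximal;
\item the sum of $\dim\ker\Sigma_m$ over these zeros is minimal;
\item the sum of $\dim(\ker\Sigma_m\cap\ker\Pi_p)$ over these zeros is minimal;
\item the number of invisible zeros in $D$ is minimal.
\end{enumerate}
Let $m=m_0$ for $|x|\ge r_0$, and let $\mathcal S=\{r_0<|x|<1\}$. Consider $m_t=m+t\dot m$ for small real $t$, where $\dot m$ is a smooth isotropic perturbation compactly supported in $\mathcal S$.

By (1), a zero $s_0\in D$ does not split. It continues as a single zero $s(t)$, which is smooth in $t$ because it is the mean of the zeros in a small disc. By upper semicontinuity, the dimensions in (2) and (3) are constant at each zero, so the corresponding spaces vary smoothly. By (4), an invisible zero stays invisible.

We record one more fact. Let $w$ be a free solution in $\R^3$ at $s=s_0$. Its total field $u_w$ is real analytic for $|x|>r_0$, and $u_w-w$ decays exponentially. If $u_w$ vanishes on an open subset of $\mathcal S$, then $w\in L^2(\R^3)$, and so $w=0$. The same argument, applied to the scalar equation for $\dv w$, gives
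\begin{equation}\label{divucp}
\dv u_w=0\text{ on an open subset of }\mathcal S\quad\Longrightarrow\quad\dv w=0 .
\end{equation}

\medskip\noindent\textbf{Step 1: $\Pi_p$ is injective on $\ker\Sigma_m(s_0)$.}
Let $g$ be in the kernel with $\Pi_pg=0$, and extend it to a family $g(t)$ with the same properties. Perturb only the density, by $\dot\rho$ supported in a closed ball $\mathcal B\subset\mathcal S$. Let $u(t)$ be the total field of $E(s(t))g(t)$ and put $f=V_{m_t}u(t)$. Since $\Pi_pJg(t)=0$, we have $\Pi_pE^Tf=0$.

With $k=s(t)/c_p$, this says that $\dv f$ annihilates all exponentials $e^{-k\vartheta\cdot x}$. By the addition theorem, $(k^2-\Delta)^{-1}\dv f$ vanishes for large $|x|$. By analyticity it is supported in $\{|x|\le r_0\}\cup\mathcal B$.

These two balls are disjoint. So the part of $\dv f$ in $\mathcal B$ is itself $k^2-\Delta$ applied to a compactly supported distribution, and it annihilates the exponentials. The part of $f$ in $\mathcal B$ is $ts(t)^2\dot\rho\,u(t)$. Dividing by $t$ and letting $t\to0$, we obtain
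\[
\int\dot\rho\;\vartheta\cdot u_{Eg}\;e^{-s_0\vartheta\cdot x/c_p}\,dx=0
\]
for all $\vartheta$ and $\dot\rho$. Thus $u_{Eg}=0$ on $\mathcal B$, and $g=0$.

\medskip\noindent\textbf{Step 2: the zero is simple.}
From now on we perturb only $\lambda$, by $\dot\lambda\in C_c^\infty(\mathcal S)$. Dots denote $t$-derivatives at $t=0$, and primes on operators denote $s$-derivatives. By \eqref{aless},
\begin{equation}\label{Tdot}
\langle\dot Tw_1,w_2\rangle=\int\dot\lambda\,(\dv u_{w_1})(\dv u_{w_2})\,dx .
\end{equation}
For $x\in\mathcal S$ define a functional on the kernel by $L_x(g)=\dv u_{Eg}(x)$. Differentiate $\Sigma_{m_t}(s(t))g(t)=0$ and pair with another kernel vector $h$. This gives
\begin{equation}\label{sdot}
\kappa s_0\int\dot\lambda\,L_x(g)L_x(h)\,dx+\dot s\;h^T\Sigma_m'g=0 .
\end{equation}
Let $\dot\lambda$ approach a point mass. We find that every form $L_x\otimes L_x$ is a multiple of the fixed form $h^T\Sigma_m'g$.

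By \eqref{divucp} and Step 1, the functionals $L_x$ have no common null vector other than $0$. Hence the kernel is spanned by one vector $g$, and $g^T\Sigma_m'g\ne0$. Therefore $s_0$ is a simple zero of the determinant, and
\begin{equation}\label{pole}
\Sigma_m(s)^{-1}=\frac{g\,g^T}{(s-s_0)\,g^T\Sigma_m'(s_0)g}+O(1).
\end{equation}

\medskip\noindent\textbf{Step 3: the zero is visible.}
Suppose not. Then $g(t)^Tr_{m_t}(s(t))=0$ for all small $t$. By the Fredholm alternative, $r_m(s_0)=\Sigma_m(s_0)h$ for some $h\in\mathcal Y$. We differentiate in $t$ and use $\Sigma_m\dot g=-(\dot\Sigma+\dot s\Sigma_m')g$. The result is
\[
\big\langle\dot T(w_\theta-\kappa s_0Eh),Eg\big\rangle+\dot s\,\big(g^Tr_m'-h^T\Sigma_m'g\big)=0 .
\]
By \eqref{sdot}, $\dot s$ is a fixed multiple of $\langle\dot TEg,Eg\rangle$. Thus there is $h_1\in\mathcal Y$, independent of $\dot\lambda$, such that $\langle\dot T(w_\theta-Eh_1),Eg\rangle=0$.

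By \eqref{Tdot}, the product $(\dv u_{w_\theta-Eh_1})(\dv u_{Eg})$ vanishes in $\mathcal S$. The second factor is not identically zero, so \eqref{divucp} gives $\dv w_\theta=\dv Eh_1$. By the Funk--Hecke formula, the $L^2$ function $\vartheta\cdot h_1(\vartheta)$ then has the spherical harmonic coefficients of a nonzero point mass at $-\theta$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $m$ satisfy the conclusions of Propositions \ref{propZ} and \ref{propV}, and suppose $\A_\theta(m)=\A_\theta(\tilde m)$. Let $s_0\in\HH$ be a zero of $\det S_m$, with kernel vector $g$.

By \eqref{pole} and visibility, $\Sigma_m^{-1}r_m$ has a simple pole at $s_0$, whose residue is a nonzero multiple of $g$. By Lemma \ref{lemdata}(b), the function $\Sigma_{\tilde m}\Sigma_m^{-1}r_m=r_{\tilde m}$ is holomorphic. Hence $\Sigma_{\tilde m}(s_0)g=0$, and by symmetry $g^T\Sigma_{\tilde m}(s_0)=0$. Then \eqref{pole} shows that $\Sigma_m^{-1}\Sigma_{\tilde m}$ has no pole at $s_0$.

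The quotient is therefore holomorphic in $\HH$. Proposition \ref{propZ} and Lemma \ref{lemdata}(a) give $\A(m)=\A(\tilde m)$.
\end{proof}

\section{Injectivity of the nonlinear map}\label{secL}

Here we prove Theorem \ref{thmD}, and then Theorems \ref{thmA} and \ref{thmB}. The two shear speeds of a medium near $m_0$ may coincide on an arbitrary closed set. We therefore replace geometric optics by estimates that do not diagonalize the system.

\subsection{Reflection in the background}
A \emph{mode} is a pair of real vectors $(k,a)$ with $k\ne0$ and either $a\parallel k$ or $a\perp k$. Its frequency is $c_p|k|$ or $c_s|k|$, respectively. Let $f=(F,\varrho)$ consist of a complex tensor with the elastic symmetries and a complex number. For two modes with the same frequency $\omega$, put
\[
\mathcal Q(f)=F_{ijl\ell}\,a_ik_ja'_lk'_\ell-\omega^2\varrho\,a\cdot a' .
\]
The next lemma is a counterpart, for near backscattering, of the linearized uniqueness in \cite{LMOSZ}.

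\begin{lemma}\label{lemalg}
Let $\xi\in\R^3\setminus\{0\}$ and $\delta>0$. Suppose that $\mathcal Q(f)=0$ whenever $k'-k=\xi$, $k\cdot\xi<0<k'\cdot\xi$, and the component of $k$ orthogonal to $\xi$ is shorter than $\delta$. Then $f=0$.
\end{lemma}

\begin{proof}
By scaling we may take $\xi=2e$ with $|e|=1$. Subscripts below indicate the vectors on which $F$ is evaluated. A $P$-mode and an $S$-mode along $e$ give $F_{peee}=0$ for all $p\perp e$.

For two modes of the same speed we have $k=p-e$ and $k'=p+e$ with $p\perp e$. Let $n=e\times p$. The pairs of polarizations $(k,k')$, $(n,n)$ and $(p+|p|^2e,\,p-|p|^2e)$ give
\begin{gather*}
F_{pppp}+2F_{ppee}+F_{eeee}-4F_{pepe}=c_p^2\varrho\,(|p|^4-1),\\
F_{npnp}-F_{nene}=c_s^2\varrho\,(|p|^2+|p|^4),\\
F_{pppp}-2|p|^2F_{ppee}+|p|^4F_{eeee}-(|p|^2-1)^2F_{pepe}=c_s^2\varrho\,(|p|^2-|p|^6).
\end{gather*}
These are polynomial identities in $p$, so we may separate them by degree. The terms of degrees $2$ and $6$ in the third identity give $F_{pepe}=-c_s^2\varrho|p|^2$ and $F_{pepe}=c_s^2\varrho|p|^2$. Hence $\varrho=0$ and $F_{pepe}=0$. The first two identities now give $F_{eeee}=F_{ppee}=F_{pppp}=F_{npnp}=0$. By polarization, every component with an even number of slots equal to $e$, the others being orthogonal to $e$, vanishes.

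The pair $(n,\,p-|p|^2e)$ then gives $(1-|p|^2)F_{nppe}-F_{ppne}=0$. So $F_{nppe}=F_{ppne}=0$. The odd function $F_{pppe}$ has angular derivative $2F_{nppe}+F_{ppne}=0$, and therefore vanishes. Thus $F_{ppp'e}=0$ for all $p,p'\perp e$, and the remaining components vanish by polarization.
\end{proof}

\subsection{Wave packets}
We need a version of the velocity bounds in \cite{HSS}.

\begin{lemma}\label{lemvel}
Let $\sH$ be the sum of a self-adjoint Fourier multiplier and a bounded self-adjoint operator. Let $A$ be a real affine function of the position or of $D=-i\nabla$. Assume that the iterated commutators of $\sH$ with $A$ are bounded and that $i[\sH,A]\le b$. Then for $\eta>0$, $\tau\ge1$, $0\le t\le\tau$ and every $N$,
\[
\big\|1(A\ge a+bt+\eta\tau)\,e^{-it\sH}\,1(A\le a)\big\|\le C\tau^{-N}.
\]
The constant depends only on $\eta$, $N$ and finitely many commutator norms.
\end{lemma}

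\begin{proof}
Write $A_t=(A-a-bt)/\tau$. Let $\phi=1(A\le a)\phi$ be a unit vector, and put $p(\alpha)=\sup_{0\le t\le\tau}\|1(A_t\ge\alpha)e^{-it\sH}\phi\|^2$. Given $0\le\alpha<\alpha'$, choose $f$ increasing from $0$ to $1$ with $f'=\chi^2$ and $\chi\in C_c^\infty(\alpha,\alpha')$. Taylor expansion of the commutator gives, for every $M$,
\begin{multline*}
\partial_tf(A_t)+i[\sH,f(A_t)]=\tau^{-1}\chi(A_t)\big(i[\sH,A]-b\big)\chi(A_t)\\
+1(A_t\ge\alpha)\,O(\tau^{-2})\,1(A_t\ge\alpha)+O(\tau^{-M}).
\end{multline*}
The first term on the right is nonpositive, and $f(A_0)\phi=0$. Integration in $t$ gives $p(\alpha')\le C\tau^{-1}p(\alpha)+C\tau^{1-M}$. Iterate this over $2N$ subintervals of $[0,\eta]$.
\end{proof}

Suppose now that $m_n\to m_0$ in $\M$, $x_n\in\overline\Omega$ and $\Lambda=\Lambda_n\to\infty$. Consider the rescaled medium $m_n(x_n+y/\Lambda)$, with density $\rho$ and static operator $P(0)$. Set $\sH=\rho^{-1/2}P(0)\rho^{-1/2}$, suppressing $n$. The background operator is $\sH_0(D)$, where $\sH_0(k)=\mu_0|k|^2I+(\lambda_0+\mu_0)kk^T$.

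\begin{lemma}\label{lempacket}
Let $k_0\ne0$, $\nu=k_0/|k_0|$ and $b=c_s^2|k_0|/2$. Let $Q$ be a sufficiently small cube centered at $k_0$, and let $\hat\phi\in C_c^\infty(\frac14Q)$, where $\frac14Q$ is the concentric cube. Fix $t_0$ and $N$. For large $n$ and $|t|\le t_0\Lambda$, the function $u(t)=\rho^{-1/2}e^{-it\sH}\phi$ satisfies
\begin{gather}
\|1_{Q^c}(D)u\|_{H^2}+\|1_{Q^c}(D)\partial_tu\|_{L^2}\le C\Lambda^{-N},\label{pa}\\
\|u\|_{H^2(\{\operatorname{sgn}(t)\,\nu\cdot y<b|t|\})}\le C\langle t\rangle^{-N},\label{pb}\\
\|\langle y\rangle^{1/2}u\|_{H^2}\le C\langle t\rangle^{1/2}.\label{pc}
\end{gather}
The constants are independent of $n$.
\end{lemma}

\begin{proof}
By ellipticity, $e^{-it\sH}\phi$ is bounded in every $H^M$, uniformly in $t$ and $n$. Commuting with $\langle y\rangle$ gives $\|\langle y\rangle e^{-it\sH}\phi\|\le C\langle t\rangle$. Interpolation proves \eqref{pc}.

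Choose a real cutoff $\chi\in C_c^\infty(Q)$, scaled to $Q$ and equal to $1$ on $\frac34Q$. Define
\begin{align*}
\widetilde\sH_0(k)&=\sH_0(k_0)+(k-k_0)\cdot\nabla\sH_0(k_0)+\chi(k)\sH_0(k-k_0),\\
\widetilde\sH&=\widetilde\sH_0(D)+\chi(D)(\sH-\sH_0)\chi(D).
\end{align*}
Since $\sH_0$ is quadratic, $\widetilde\sH_0=\sH_0$ on $\frac34Q$. The function $\tilde u=e^{-it\widetilde\sH}\phi$ has its Fourier transform supported in $Q$.

Commuting $\widetilde\sH$ with $\Lambda D_j$ differentiates the coefficients in the variable $x$. So all these iterated commutators tend to zero in norm. Apply Lemma \ref{lemvel} to $\pm\widetilde\sH$ and $A=\pm\Lambda D_j$, with $\tau=t_0\Lambda$ and small $\eta$. It shows that $\tilde u$ has frequencies in $\frac12Q$, up to $O(\Lambda^{-\infty})$.

The coefficients of $\sH$ vary on the scale $\Lambda$, so they couple separated frequency sets only by $O(\Lambda^{-\infty})$. It follows that $(\sH-\widetilde\sH)\tilde u=O(\Lambda^{-\infty})$. By Duhamel's formula, $e^{-it\sH}\phi-\tilde u=O(\Lambda^{-\infty})$ in $L^2$, and by interpolation in every $H^M$. This gives \eqref{pa}.

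We have $\nu\cdot\nabla\sH_0(k_0)=2\sH_0(k_0)/|k_0|\ge4b$. Thus $i[\widetilde\sH,\nu\cdot y]\ge3b$ if $Q$ is small and $n$ is large. For $t\ge1$, apply Lemma \ref{lemvel} with $A=-\nu\cdot y$, $a=bt/2$, $\tau=t$ and $\eta=b/2$. Since $\phi$ is a Schwartz function, we find $\tilde u=O(t^{-\infty})$ in $L^2(\{\nu\cdot y\le2bt\})$. Negative times are symmetric, and interpolation gives \eqref{pb}.
\end{proof}

\subsection{Uniqueness of the parameters}
\begin{proof}[Proof of Theorem \ref{thmD}]
Suppose that the theorem fails. Then there are $m_n^1\ne m_n^2$, both tending to $m_0$, with $\A(m_n^1)=\A(m_n^2)$. Let $f_n=m_n^1-m_n^2$, and denote its H\"older seminorm of exponent $1/2$ by $[f_n]$. Since $f_n=0$ in $\Omega^c$, we have $\|f_n\|_\infty\le[f_n]$. Choose distinct $x_n,x_n'\in\overline\Omega$ with
\[
|f_n(x_n)-f_n(x_n')|\ge\tfrac12[f_n]\,|x_n-x_n'|^{1/2},
\]
and put $\Lambda=\Lambda_n=|x_n-x_n'|^{-1}$. After passing to a subsequence, one of two cases occurs.

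\medskip\noindent\textbf{Case 1: $\Lambda_n$ is bounded.}
A subsequence of $f_n/[f_n]$ converges uniformly to some $f\ne0$ supported in $\overline\Omega$. For $s>0$ and plane waves $w,w'$, the left side of \eqref{aless} vanishes. The total fields converge to $w$ and $w'$ in $X$. Divide by $[f_n]$, pass to the limit, and continue analytically to $s\in i\R$. This gives $\mathcal Q(\hat f(k'-k))=0$ for all pairs of modes with equal frequency. By Lemma \ref{lemalg}, $f=0$, a contradiction.

\medskip\noindent\textbf{Case 2: $\Lambda_n\to\infty$.}
Define
\[
g_n(y)=\Lambda^{1/2}\,\frac{f_n(x_n+y/\Lambda)-f_n(x_n)}{[f_n]} .
\]
A subsequence converges locally uniformly to a function $g$ with $g\ne0$ and $|g(y)|\le|y|^{1/2}$. We shall show that $\hat g$ is supported at the origin. Then $g$ is a polynomial, which these two properties exclude.

Fix a unit vector $\nu$ and $r,r'>0$. Let $u$ and $v$ be packets as in Lemma \ref{lempacket} for the rescaled media $m_n^1$ and $m_n^2$. We take their cubes to be disjoint and centered at $r\nu$ and $-r'\nu$. For $f=(F,\varrho)$ write
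\[
\mathcal I_t(f;u,v)=\int\big(F_{ijk\ell}\partial_ku_\ell\,\partial_j\bar v_i-\varrho\;i\partial_tu\cdot\bar v\big)\,dy .
\]
Let $\tilde f_n(y)=f_n(x_n+y/\Lambda)$. The equations for $u$ and $v$ imply
\begin{equation}\label{green}
\mathcal I_t(\tilde f_n;u,v)=i\frac d{dt}\int\rho_2\,u\cdot\bar v\,dy .
\end{equation}

Take $t_1=t_0\Lambda$ with $t_0$ large. By \eqref{pb}, both $u(-t_1)$ and $v(t_1)$ are $O(\Lambda^{-\infty})$ in $H^2(|y|<4\Lambda)$. Cut them off smoothly to functions $\phi_-,\phi_+$ supported in $\{|y|\ge3\Lambda\}$, where both media equal $m_0$. Let $u^\flat,v^\flat$ be the solutions with these values at times $-t_1$ and $t_1$. They differ from $u,v$ by $O(\Lambda^{-\infty})$ in $H^2$.

For $u^\flat,v^\flat$, the integral of \eqref{green} over $[-t_1,t_1]$ equals
\[
i\big((e^{-2it_1\sH_1}-e^{-2it_1\sH_2})\phi_-,\,\phi_+\big)_{L^2}.
\]
By Lemma \ref{lemdata}(a), the resolvents of $\sH_1$ and $\sH_2$ have the same matrix elements between $\phi_-$ and $\phi_+$. The spectral measures therefore agree, and this quantity is zero. Returning to $u$ and $v$, we obtain
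\[
\int_{-t_1}^{t_1}\mathcal I_t(\tilde f_n;u,v)\,dt=O(\Lambda^{-\infty})[f_n].
\]
The same bound holds with the constant $f_n(x_n)$ in place of $\tilde f_n$, by \eqref{pa} and the disjointness of the cubes. Hence
\[
\int_{-t_1}^{t_1}\mathcal I_t(g_n;u,v)\,dt\to0 .
\]

The half spaces in \eqref{pb} for $u$ and for $v$ cover $\R^3$. With \eqref{pc} and $|g_n(y)|\le|y|^{1/2}$, this gives $|\mathcal I_t(g_n;u,v)|\le C\langle t\rangle^{-2}$. For fixed $t$, the packets converge in $H^2$ to the free packets $u_0,v_0$, and \eqref{pc} lets us pass to the limit in $\mathcal I_t$. Dominated convergence yields
\begin{equation}\label{limit}
\int_\R\mathcal I_t(g;u_0,v_0)\,dt=0 .
\end{equation}

Now fix $\xi_0\ne0$ and speeds $c,c'\in\{c_p,c_s\}$. Take $\nu=-\xi_0/|\xi_0|$, and choose $r,r'$ with $cr=c'r'$ and $r+r'=|\xi_0|$. Let the initial Fourier transforms of the packets be arbitrary scalar test functions times smooth polarizations $a(k)$, $a'(k')$ of these speeds. Then \eqref{limit} says that
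\[
\delta(c^2|k|^2-c'^2|k'|^2)\;\mathcal Q\big(\hat g(k'-k)\big)=0
\]
near $(r\nu,-r'\nu)$. There the following are local coordinates: $\xi=k'-k$, the component $p$ of $k$ orthogonal to $\nu$, and $c^2|k|^2-c'^2|k'|^2$. So the product is well defined, and $\mathcal Q(\hat g(\xi))=0$ near $\xi_0$ for each small $p$.

These linear conditions depend smoothly on $\xi$. By Lemma \ref{lemalg}, finitely many of them have rank $22$ at $\xi_0$. Hence $\hat g=0$ near $\xi_0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\mathcal U$ be an open neighborhood on which $\A$ is injective. Intersect it with the residual set of Theorem \ref{thmC} for $\mathcal N=\M$.
\end{proof}

For the isotropic theorem we use the following special case of \cite[Theorem 1.1]{DDDZ}.

\begin{proposition}\label{propDDDZ}
Let two isotropic media be smooth on a closed ball in $\R^3$, with $\mu>0$, $3\lambda+2\mu>0$ and $\rho>0$. Let $\omega>0$ be a frequency at which both Dirichlet problems are uniquely solvable. If their displacement-to-traction maps at frequency $\omega$ agree, then the media agree.
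\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take the residual set of Theorem \ref{thmC} for $\mathcal N=\M_{\iso}$. Then $\A_\theta(m)=\A_\theta(\tilde m)$ implies $\A(m)=\A(\tilde m)$.

For $s>0$, let $N_m(s)$ be the displacement-to-traction map of $P_m(s)$ on $\{|x|<2\}$. Let $N_{\rm ext}(s)$ be the corresponding map for decaying solutions in $\{|x|>2\}$, which depends only on $m_0$. For a source $f$ on the sphere $|x|=2$, the trace of $G_mf$ is $(N_m+N_{\rm ext})^{-1}f$. Lemma \ref{lemdata}(a) therefore gives $N_m(s)=N_{\tilde m}(s)$.

Both maps are holomorphic in $s^2$ near the origin. So they also agree at $s^2=-\omega^2$ for small $\omega>0$, and Proposition \ref{propDDDZ} gives $m=\tilde m$.
\end{proof}

\end{document}
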